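\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newcommand{\efg}{\pi_1^{\mathrm{\acute{e}t}}}
\newcommand{\pefg}{\pi_1^{\mathrm{pro\acute{e}t}}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\title[Congruence subgroups of complex hyperbolic lattices]{Congruence subgroups of complex hyperbolic lattices via pro-étale fundamental groups}
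\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the pro-étale fundamental group of the supersingular locus of a compact unitary Shimura variety of signature \((n,1)\), \(n\geq 4\), at an inert prime \(p\). We show that it has Kazhdan's property (T), and that away from \(p\) it has the same finite quotients as the corresponding lattice in \(\SU(n,1)\). For lattices of the simplest type, we deduce that a cover is a congruence cover exactly when it splits over the supersingular Fermat curves. We also prove a uniform spectral gap for the supersingular graphs of all finite covers, and retract the Rapoport--Zink space onto a tree of Fermat curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{vdH}, van den Hove uses the torsor of Caraiani and Scholze \cite{CS} to identify the pro-étale fundamental group of the supersingular locus of the Siegel threefold with a group of quasi-isogenies. This amounts to the simple connectedness of a Rapoport--Zink space. For Shimura varieties uniformized by the complex ball, the analogous statement already fails in dimension two, where the supersingular locus is a union of Fermat curves. The aim of this paper is to show that in dimension at least four, this failure governs the non-congruence covers of the Shimura variety, and that the pro-étale fundamental group is nevertheless rigid.

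Let \(\Gamma\subset\SU(n,1)\) be a cocompact arithmetic lattice, which we take to be a sufficiently small congruence subgroup. It is of the \emph{simplest type} if it comes from a hermitian form over a CM field. For a set of primes \(p\) of positive density, which we call \emph{admissible} (Definition \ref{def admissible}), the ball quotient has a smooth projective reduction \(X_k\) over \(k=\overline{\IF}_p\), whose supersingular locus \(Z\) has dimension \(\lfloor n/2\rfloor\). This locus is the quotient of a Rapoport--Zink space by a group \(\Delta\) of quasi-isogenies. It is stratified, and the one-dimensional strata are Fermat curves of degree \(p+1\). Our main theorem is the following (cf.~Theorems \ref{thm T} and \ref{thm congruence}, Propositions \ref{prop generation} and \ref{prop lefschetz}, and Corollary \ref{cor large}).

\begin{theorem}\label{main}
Let \(n\geq 4\), let \(p\) be admissible, and put \(\Pi=\pefg(Z,z)\).
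\begin{enumerate}
\item The group \(\Pi\) has Kazhdan's property (T).
\item The kernel of \(\Pi\to\Delta\) is topologically generated by the conjugates of the fundamental groups of the Fermat curves. It surjects onto every discrete group generated by finitely many involutions.
\item The profinite completion of \(\Pi\) is \(\efg(X_k,z)\). In particular, \(\Pi\) and \(\Gamma\) have the same finite quotients of order prime to \(p\).
\item If \(\Gamma\) is of the simplest type, such a quotient of \(\Gamma\) is a congruence quotient if and only if the corresponding cover of \(X_k\) splits over every Fermat curve.
\end{enumerate}
\end{theorem}

A given finite quotient has order prime to almost all admissible primes, so (4) characterizes the congruence subgroups among all subgroups of finite index. By a theorem of Kazhdan \cite{Kaz}, lattices of the simplest type virtually surject onto \(\IZ\), and so have an infinite congruence kernel. Little is known about its structure; see \cite{Sto} for recent results on the profinite completions of these lattices. Statement (4) is in the spirit of Ihara's theorem that supersingular points detect congruence covers of modular curves \cite{Iha}. Ihara's condition involves Frobenius, whereas ours is geometric.

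Statement (1) contrasts with the complex picture, as no lattice in \(\SU(n,1)\) has property (T). It also does not follow from property (T) for \(\Delta\), since by (2) the kernel is very far from having this property. The bound \(n\geq 4\) is sharp: for \(n=2,3\), the group \(\Delta\) is free.

We now explain the strategy. The strata of the Rapoport--Zink space are indexed by a Bruhat--Tits building, by work of Vollaard and Wedhorn \cite{Vol,VW}. In a cover, the incidence geometry of the strata is no longer a building, and we have no description of it. But only one type of rank two residue changes, namely the configuration of points and curves on a two-dimensional stratum. The key observation is that \emph{the Hodge index theorem bounds the second eigenvalue of this configuration, on every finite étale cover, by its value for the building}. The bound is sharp enough to show that the curves generate the fundamental group of the surface. It is also small enough for Garland's method \cite{Gar}, which gives property (T) with uniform constants. In particular we get the following, cf.~Corollary \ref{cor expander}.

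\begin{theorem}\label{intro expander}
Let \(n\geq 4\), and let \(T\to X_k\) be any connected finite étale cover. Consider the random walk on the superspecial points of \(T\) which picks a lift of a Fermat curve through the current point, and then a superspecial point on this lift. Its spectral gap is at least \(1/16\).
\end{theorem}

No congruence condition is imposed here. The corresponding statement for the Laplacians of the complex covers is false whenever \(\Gamma\) virtually surjects onto \(\IZ\).

The size of the kernel in Theorem \ref{main}(2) comes from a local result, cf.~Theorem \ref{thm retraction}. Write \(\Mm_n\) for the perfection of a connected component of the basic unramified unitary Rapoport--Zink space of signature \((n,1)\).

\begin{theorem}
For \(n\geq 4\), there is a retraction \(\Mm_n\to\Mm_{n-2}\). Hence \(\Mm_n\) retracts onto an infinite tree of Fermat curves.
\end{theorem}

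Several of our tools have earlier sources. The use of the Hodge index theorem to control covers goes back to Nori \cite{Nor}. We use Garland's method in the form given by Dymara--Januszkiewicz \cite{DJ} and Kassabov \cite{Kas}. The geometry of the individual strata has been studied by Cheng \cite{Che}, and for surfaces the projection in Proposition \ref{prop projection} appears in his work. Statement (3) is a short consequence of the Hasse invariants of \cite{Box,GK}. Finally, we stress that Theorem \ref{main} does not compute the congruence kernel, and does not decide whether it is finite for lattices defined by division algebras.

\textbf{Outline.} Section \ref{sec pefg} collects what we need about pro-étale fundamental groups. Section \ref{sec DL} treats a single stratum and contains the Hodge index estimate. In Section \ref{sec RZ} we pass to the Rapoport--Zink space, and in Section \ref{sec T} we prove property (T). Section \ref{sec Shimura} applies this to Shimura varieties.

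\section{The pro-étale fundamental group}\label{sec pefg}

Throughout, \(p\) is an odd prime and \(k=\overline{\IF}_p\). Let \(Z\) be a connected, locally topologically noetherian scheme with a geometric point \(z\), and let \(\Pi=\pefg(Z,z)\). We use the following facts.

\begin{enumerate}
\item[(a)] Geometric covers of \(Z\) correspond to discrete sets with a continuous \(\Pi\)-action, and the open subgroups of \(\Pi\) form a basis of neighbourhoods of the identity \cite[Theorem 1.10, Lemma 7.3.9]{BS}.
\item[(b)] The profinite completion of \(\Pi\) is \(\efg(Z,z)\). If \(Z\) is normal, the two groups are equal \cite[Lemmas 7.4.3 and 7.4.10]{BS}.
\item[(c)] Geometric covers are invariant under universal homeomorphisms \cite[Proposition 2.17]{Lar}. We therefore pass freely between a scheme and its perfection.
\item[(d)] Suppose \(Z\) is of finite type over \(k\), with normalization \(\coprod Y_i\). Then a geometric cover of \(Z\) is the same as a set with continuous actions of the \(\efg(Y_i)\) and an action of a finitely generated free group, subject to a fixed set of relations. This is the van Kampen theorem of \cite[Corollary 3.19]{Lar}; see also \cite{YZ}.
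\end{enumerate}

A \emph{path} between two geometric points is an isomorphism of their fibre functors. A continuous unitary representation \(\Hh\) of \(\Pi\) defines a Hilbert space \(\Hh_s\) at each geometric point \(s\), and each path induces an isometry between these spaces. Let \(Y\to Z\) be a morphism with \(Y\) normal and connected. A \emph{flat section} of \(\Hh\) over \(Y\) is a family of vectors, one at each geometric point of \(Y\), compatible with all paths in \(Y\). Equivalently, it is a vector of \(\Hh_s\) fixed by the profinite group \(\efg(Y,s)\).

Recall that \(\Pi\) has \emph{property (T)} if it has a \emph{Kazhdan pair} \((\Sigma,\varepsilon)\) with \(\Sigma\) compact. This means that a continuous unitary representation has a nonzero invariant vector as soon as it has a unit vector \(v\) with \(\sup_{g\in\Sigma}\|gv-v\|<\varepsilon\).

\section{Covers of Deligne--Lusztig varieties}\label{sec DL}

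Let \(W\) be a nondegenerate hermitian space of dimension \(2e+1\) over \(\IF_{p^2}\). We extend the form to \(W_k\) so that \(\langle a,b\rangle=\sum a_ib_i^p\) in orthonormal coordinates. Let \(\tau\) raise these coordinates to the power \(p^2\). Then
\begin{equation}\label{eq tau}
\langle\tau a,b\rangle=\langle b,a\rangle^p.
\end{equation}
For a subspace \(U\subseteq W_k\), put \(U^\perp=\{a:\langle a,U\rangle=0\}\).

\begin{definition}
Let \(Y(W)\) be the closed subscheme of the Grassmannian of \(e\)-dimensional subspaces \(U\subset W_k\) given by \(\langle U,U\rangle=0\). For a nonzero isotropic vector \(x\in W\), let \(D_x\cong Y(x^\perp/x)\) be the locus where \(x\in U\).
\end{definition}

The variety \(Y(W)\) is irreducible of dimension \(e\). Up to universal homeomorphism, the complement of the union of the \(D_x\) is a Deligne--Lusztig variety for a Coxeter element \cite{Vol,VW}, so it is affine \cite{Lus}. For \(e=1\), we get the Fermat curve of degree \(p+1\). Write \(\Uu\) for the tautological bundle, and \(\Oo(1)=\det\Uu^\vee\).

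\begin{lemma}\label{lem tangent}
The variety \(Y(W)\) is smooth, with tangent space \(\Hom(U,U^\perp/U)\) at \(U\). The divisor \(D_x\) has tangent space \(\Hom(U/x,U^\perp/U)\) and normal bundle \(\Oo(1-p)\). Moreover, \(Y(W)\) contains no rational curve.
\end{lemma}
\begin{proof}
Since \(p\)-th powers have derivative zero, the differential of the \(e^2\) equations sends \(\phi\in\Hom(U,W_k/U)\) to \((u,u')\mapsto\langle\phi(u),u'\rangle\). It is surjective, and has the stated kernel. The same computation applies to \(D_x\), whose normal bundle is therefore \(\Uu^\perp/\Uu\). The bundle \(\Uu^\perp\) is the kernel of a surjection from \(W\otimes\Oo\) to the Frobenius pullback of \(\Uu^\vee\). Taking determinants gives \(\Uu^\perp/\Uu=\Oo(1-p)\).

It follows that the cotangent bundle is \(\Uu(p-1)=(\bigwedge^{e-1}\Uu^\vee)(p-2)\). This is globally generated, which rules out rational curves.
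\end{proof}

Now let \(e=2\) and \(Y=Y(W)\). There are \((p^2+1)(p^5+1)\) curves \(D_x\). Call a point of \(Y\) \emph{special} if it is defined over \(\IF_{p^2}\). Each curve contains \(p^3+1\) special points, and each special point lies on \(p^2+1\) curves. Two distinct curves meet in at most one point, which is special. By Lemma \ref{lem tangent}, they meet transversally, and
\begin{equation}\label{eq numbers}
D_x\cdot\Oo(1)=p+1,\qquad D_x^2=-(p^2-1).
\end{equation}

Let \(Y'\to Y\) be a connected finite étale cover. By a \emph{curve} of \(Y'\) we mean a connected component \(C\) of the preimage of some \(D_x\), and we write \(m_C\) for its degree over \(D_x\). A point of \(Y'\) is special if its image is.

\begin{proposition}\label{prop hodge}
Let \(f\) be a complex-valued function on the set of curves of \(Y'\) with \(\sum_C m_Cf(C)=0\). Then
\[
\sum_{s\ \mathrm{special}}\Big|\sum_{C\ni s}f(C)\Big|^2\leq(p^3+p^2)\sum_C m_C|f(C)|^2.
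\]
\end{proposition}
\begin{proof}
We may assume \(f\) is real. By \eqref{eq numbers}, the divisor \(D=\sum f(C)C\) is orthogonal to the ample pullback of \(\Oo(1)\). So \(D^2\leq 0\) by the Hodge index theorem. On the other hand, \(C^2=-m_C(p^2-1)\), and \(C\) contains \(m_C(p^3+1)\) special points. Distinct curves meet transversally, and only in special points. Hence
\begin{align*}
D^2&=-(p^2-1)\sum_Cm_Cf(C)^2+\sum_s\Big(\Big(\sum_{C\ni s}f(C)\Big)^2-\sum_{C\ni s}f(C)^2\Big)\\
&=\sum_s\Big(\sum_{C\ni s}f(C)\Big)^2-(p^3+p^2)\sum_Cm_Cf(C)^2.\qedhere
\end{align*}
\end{proof}

\begin{corollary}\label{cor split}
A finite étale cover of the surface \(Y\) which splits over every \(D_x\) is split.
\end{corollary}
\begin{proof}
We may assume the cover \(Y'\) is connected, of degree \(m\). All \(m_C\) are equal to \(1\), so \(Y'\) has \(N=m(p^2+1)(p^5+1)\) curves, any two of which meet at most once. Let \(M\) be the \(N\times N\) matrix counting the special points common to two curves. It is the matrix of the form on the left of Proposition \ref{prop hodge}, so it is positive semidefinite.

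The diagonal entries of \(M\) are \(p^3+1\). Each row has \(p^2(p^3+1)\) further entries equal to \(1\), and the others vanish. With \(\mu=p^3+p^2\), this gives
\[
\tr(M^2-\mu M)=N(p^3+1)\big((p^3+1)+p^2-\mu\big)=N(p^3+1).
\]
The constant function has eigenvalue \(\lambda=(p^2+1)(p^3+1)\). By Proposition \ref{prop hodge}, all other eigenvalues lie in \([0,\mu]\), so their contribution to this trace is at most zero. Therefore
\[
N(p^3+1)\leq\lambda(\lambda-\mu)=(p^2+1)(p^3+1)(p^5+1),
\]
which says that \(m\leq 1\).
\end{proof}

We return to arbitrary \(e\geq 1\), and fix a nonzero isotropic \(x\in W\). If \(U\in Y(W)\) is contained in \(x^\perp\), then \(U+kx\) is isotropic, so \(x\in U\). Thus away from \(D_x\), the image of \(U\cap x^\perp\) in \((x^\perp/x)_k\) is a point of \(Y(x^\perp/x)\).

\begin{proposition}\label{prop projection}
This rule extends to a morphism \(f_x\colon Y(W)\to Y(x^\perp/x)\). Its restriction to \(D_x=Y(x^\perp/x)\) is \(\tau\).
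\end{proposition}
\begin{proof}
A rational map from a smooth variety to a proper variety without rational curves is a morphism \cite[VI.1]{Kol}. So the first claim follows from Lemma \ref{lem tangent}.

For the second, we may assume \(e\geq 2\). Write \(W=\IF_{p^2}x\oplus\IF_{p^2}x^*\oplus W'\), where \(x^*\) is isotropic, \(\langle x,x^*\rangle=1\), and \(W'\) is orthogonal to both. By density, it is enough to compute \(f_x(kx\oplus U)\) for \(U\in Y(W')\) with \(\tau U\neq U\).

Inside \(W'_k\), the space \(U^\perp\) contains \(U\) and \(\tau U\) as hyperplanes, and is too large to be isotropic. By \eqref{eq tau}, the form on it is therefore
\begin{equation}\label{eq rank one}
\langle a,b\rangle=\ell(a)\,\ell'(b)^p,\qquad \ker\ell=\tau U,\quad\ker\ell'=U,
\end{equation}
for linear forms \(\ell,\ell'\). In particular, \(U\) and \(\tau U\) are the only isotropic hyperplanes of \(U^\perp\).

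Choose a \(k[[t]]\)-point of \(Y(W)\) through \(kx\oplus U\) and transverse to \(D_x\). It has a basis
\[
x+tw+\delta_0x^*,\qquad u_i+\delta_ix^*\quad(1\leq i<e),
\]
with \(w,u_i\in W'\otimes k[[t]]\) and all \(\delta_i\in tk[[t]]\). The \(u_i(0)\) span \(U\), and \(w(0)\in U^\perp\setminus U\) by Lemma \ref{lem tangent}. Isotropy gives
\[
\delta_0+\delta_0^p=-t^{p+1}\langle w,w\rangle,\qquad\delta_i=-t^p\langle u_i,w\rangle\quad(i\geq 1).
\]
So \(\delta_0/t\) has valuation at least \(p\). By \eqref{eq rank one} and \(U\neq\tau U\), some \(\delta_i\) with \(i\geq1\) has valuation exactly \(p\).

Over \(k((t))\), the image of our point under \(f_x\) is the hyperplane in the span of \(w\) and the \(u_i\) cut out by the linear form \(w\mapsto\delta_0/t\), \(u_i\mapsto\delta_i\). Dividing this form by \(t^p\), we see that the limit is an isotropic hyperplane of \(U^\perp\) different from \(U\). So it is \(\tau U\).
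\end{proof}

\section{The Rapoport--Zink space}\label{sec RZ}

Let \(n\geq 2\) and \(d=\lfloor n/2\rfloor\). Consider the Rapoport--Zink space of principally polarized supersingular \(p\)-divisible groups with a unitary action of \(\IZ_{p^2}\) of signature \((n,1)\). Let \(\Mm=\Mm_n\) be the perfection of a connected component of its reduced subscheme. We recall its structure from \cite{Vol,VW}.

There is a hermitian space \(V\) of dimension \(n+1\) over \(\IQ_{p^2}\) such that \(\SU(V)\) acts on \(\Mm\). A \emph{vertex lattice} is a lattice \(\Lambda\subset V\) with \(p\Lambda^\vee\subseteq\Lambda\subseteq\Lambda^\vee\). The hermitian space \(W_\Lambda=\Lambda/p\Lambda^\vee\) has odd dimension \(2e+1\), and we call \(e\in\{0,\ldots,d\}\) the \emph{type} of \(\Lambda\). The chains of vertex lattices form the Bruhat--Tits building of \(\SU(V)\).

\begin{theorem}[Vollaard--Wedhorn]\label{thm VW}
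The scheme \(\Mm\) is the locally finite union of closed subschemes \(Y_\Lambda\), indexed by the vertex lattices, and \(Y_\Lambda\) is the perfection of \(Y(W_\Lambda)\). Its \(k\)-points are the lattices \(L\) over the Witt vectors of \(k\) with \(p\Lambda^\vee\subseteq L\subseteq\Lambda\) and \(L/p\Lambda^\vee\in Y(W_\Lambda)\), where we extend scalars. The intersection \(Y_{\Lambda_1}\cap Y_{\Lambda_2}\) is \(Y_{\Lambda_1\cap\Lambda_2}\) if \(\Lambda_1\cap\Lambda_2\) is a vertex lattice, and is empty otherwise.
\end{theorem}

Vollaard and Wedhorn use subspaces \(U\supseteq U^\perp\) of dimension \(e+1\); the map \(U\mapsto U^\perp\) is a universal homeomorphism onto our model. We call the \(Y_\Lambda\) \emph{strata}. Those of dimension zero are the \emph{superspecial points}, and those of dimension one are the \emph{Fermat curves}. The strata of codimension one in \(Y_\Lambda\) are the \(D_x\).

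A chamber of the building is a flag of strata \(Y_0\subset\cdots\subset Y_d\). A \emph{residue of type \(I\)} consists of the chambers obtained from a given one by varying the \(Y_i\) with \(i\in I\). If \(I=\{i\}\), we call it an \emph{\(i\)-panel}.

In the next lemma, \(\Delta\subset\SU(V)\) is a discrete subgroup, possibly trivial, and \(\Mm\to Z\) is a \(\Delta\)-torsor. If \(T\to Z\) is a geometric cover, a \emph{lift} of a stratum \(Y\) is a connected component of \(T\times_ZY\). It is finite étale over \(Y\) by (b). A superspecial point of \(T\) is the image of a lift of a superspecial point.

\begin{lemma}\label{lem connected}
If \(T\) is connected, any two of its superspecial points are joined by a chain of lifts of Fermat curves, with consecutive lifts meeting in a superspecial point. Consequently, if \(z\) is superspecial, the loops composed of paths in Fermat curves between superspecial points are dense in \(\pefg(Z,z)\).
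\end{lemma}
\begin{proof}
Call two superspecial points equivalent if they are joined by such a chain. We first show, by induction on \(e\), that all superspecial points on a lift \(Y'\) of an \(e\)-dimensional stratum are equivalent. This is clear for \(e\leq 1\). For \(e\geq2\), the preimage of \(\bigcup D_x\) in \(Y'\) has affine complement, so it is connected \cite[II, Corollary 6.2]{Har}. Its irreducible components are lifts of strata. By Theorem \ref{thm VW}, two such lifts which meet contain a common lift of a stratum, and hence a common superspecial point. This completes the induction.

Now attach to each equivalence class the union of the images in \(T\) of all lifts of strata containing a point of that class. These sets are closed, locally finite and cover \(T\). They are disjoint, by the same observation applied to \(T\times_Z\Mm\). So there is only one class.

It follows that the subgroup of loops in the statement acts transitively on the cosets of every open subgroup of \(\pefg(Z,z)\). By (a), it is dense.
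\end{proof}

\begin{proposition}\label{prop generation}
Let \(n\geq 4\). A geometric cover of \(\Mm\) which splits over every Fermat curve is split. Hence \(\pefg(\Mm)\) is topologically generated by the conjugates of the fundamental groups of these curves.
\end{proposition}
\begin{proof}
Let \(T\) be such a cover, which we may assume to be connected. Attach to each chamber the fibre of \(T\) at its point \(Y_0\). The fibres of adjacent chambers are canonically identified. For an \(i\)-panel with \(i\geq 1\) the point does not change, and for a \(0\)-panel we use the splitting over the curve \(Y_1\).

These identifications have trivial monodromy in every residue of rank two. For type \(\{0,1\}\), this is Corollary \ref{cor split}. In the other cases, either the point or the curve is constant on the residue. Since buildings are simply \(2\)-connected \cite[Theorem 4.3]{Ron}, the monodromy along every closed gallery is trivial.

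Any two chambers with the same point are joined by a gallery in which this point is constant. So every closed chain of Fermat curves comes from a closed gallery, and Lemma \ref{lem connected} shows that \(T\) has degree one.

For the last claim, let \(N\) be the normal subgroup generated by the groups of the curves, and let \(U\) be an open subgroup. The cover corresponding to \(NU\) is connected and split, so \(NU=\pefg(\Mm)\). Thus \(N\) is dense.
\end{proof}

We next show that the covers of Fermat curves do not collapse in \(\Mm\). The projections \(f_x\) are not compatible with the inclusions of strata, but they become so after a twist by powers of \(\tau\). Note that \(\tau\) is compatible with these inclusions, and so defines an automorphism of the perfect scheme \(\Mm\).

\begin{theorem}\label{thm retraction}
For \(n\geq 4\), there are morphisms \(\Mm_{n-2}\to\Mm_n\to\Mm_{n-2}\) whose composition is the identity.
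\end{theorem}
\begin{proof}
Fix a nonzero isotropic \(x\in V\). The space \(V'=x^\perp/\IQ_{p^2}x\) is the one attached to \(\Mm_{n-2}\). For a lattice \(L\), let \(L'\) be the image of \(L\cap x^\perp\) in \(V'\), and similarly after extending scalars. For a vertex lattice \(\Lambda\), let \(x_\Lambda\) generate \(\Lambda\cap\IQ_{p^2}x\), and define \(h(\Lambda)\in\IZ\) by
\[
p\Lambda^\vee\cap\IQ_{p^2}x=p^{-h(\Lambda)}\IZ_{p^2}x.
\]
We define \(f_\Lambda\colon Y_\Lambda\to Y_{\Lambda'}\) according to the image \(\bar x\) of \(x_\Lambda\) in \(W_\Lambda\).
\begin{itemize}
\item If \(\bar x\neq0\), then \(x_\Lambda\) lies in a self-dual hyperbolic plane \(H\), with \(\Lambda=H\perp\Lambda'\). We have \(W_{\Lambda'}=\bar x^\perp/\bar x\), and we let \(f_\Lambda=f_{\bar x}\). Away from \(D_{\bar x}\), this map is \(L\mapsto L'\).
\item If \(\bar x=0\), we split off a plane from \(\Lambda^\vee\) in the same way, using the form multiplied by \(p\). This gives \(\Lambda=H\perp\Lambda'\) with \(x_\Lambda\in H=pH^\vee\). Then \(W_{\Lambda'}=W_\Lambda\), and we let \(f_\Lambda\) be the resulting isomorphism, which is \(L\mapsto L'\) everywhere.
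\end{itemize}

We claim that the morphisms \(\tau^{h(\Lambda)}\circ f_\Lambda\) are compatible with restriction. It suffices to consider a stratum \(Y_{\Lambda_1}=D_y\subset Y_\Lambda\) of codimension one. Here \(p\Lambda_1^\vee\) is the preimage in \(\Lambda\) of the line through \(y\). If this line is spanned by \(\bar x\), then \(h(\Lambda_1)=h(\Lambda)+1\), and \(f_\Lambda\) restricts to \(\tau\circ f_{\Lambda_1}\) by Proposition \ref{prop projection}. Otherwise \(h(\Lambda_1)=h(\Lambda)\), and both \(f_\Lambda\) and \(f_{\Lambda_1}\) are given by \(L\mapsto L'\) on a dense open subset of \(D_y\). This proves the claim.

Intersections of perfect closed subschemes of a perfect scheme are reduced, so these morphisms glue to a morphism \(\Mm_n\to\Mm_{n-2}\). To get a section, choose a hyperbolic plane \(H=pH^\vee\) in which \(x\) is primitive, and send \(L'\) to \(H\perp L'\). The function \(h\) vanishes on the vertex lattices \(H\perp\Lambda'\), so the composition is the identity.
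\end{proof}

\begin{corollary}\label{cor large}
For \(n\geq 2\), every discrete group generated by finitely many involutions is a continuous quotient of \(\pefg(\Mm_n)\).
\end{corollary}
\begin{proof}
By Theorem \ref{thm retraction}, we may assume \(n\in\{2,3\}\). The building is then a tree, so \(\Mm_n\) retracts onto any connected union of \(r\) Fermat curves, by collapsing the remaining branches. By \cite[Theorem 1.3]{vdH}, the fundamental group of this union is the Noohi coproduct of the groups of the \(r\) curves. Each curve has positive genus, and hence a connected étale double cover.
\end{proof}

\section{Property (T)}\label{sec T}

In this section \(n\geq 4\), so that \(d\geq 2\). Let \(\Delta\subset\SU(V)\) be a torsion-free cocompact lattice, and let \(\Mm\to Z\) be a \(\Delta\)-torsor. Fix a superspecial base point \(z\), and a continuous unitary representation \(\Hh\) of \(\Pi=\pefg(Z,z)\).

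\begin{construction}
For a chamber \(c\), let \(s(c)\) be the image in \(Z\) of its point \(Y_0\). Let \(\bH\) be the Hilbert space of \(\Delta\)-invariant functions \(c\mapsto f(c)\in\Hh_{s(c)}\). It is a finite direct sum, indexed by the orbits of chambers.

For \(i\geq 1\), let \(\bH_i\subseteq\bH\) consist of the functions which are constant on each \(i\)-panel. Let \(\bH_0\) consist of the functions whose values on each \(0\)-panel are the values of a flat section over the corresponding curve \(Y_1\). We write \(P_i\) for the orthogonal projection onto \(\bH_i\).
\end{construction}

A function in \(\bigcap_{i\geq1}\bH_i\) depends only on the point \(s(c)\). If it also lies in \(\bH_0\), it is compatible with all paths in Fermat curves. So by Lemma \ref{lem connected}, evaluation at \(z\) gives
\begin{equation}\label{eq invariants}
\bigcap_{i=0}^d\bH_i\cong\Hh^\Pi.
\end{equation}
For \(i\neq j\), let \(c_{ij}\) be the supremum of \(|\langle f,g\rangle|\) over all \(f\in\bH_i\) and \(g\in\bH_j\) of norm at most one which are orthogonal to \(\bH_i\cap\bH_j\).

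\begin{lemma}\label{lem angles}
We have \(c_{ij}=0\) if \(|i-j|\geq 2\), and
\[
c_{01}^2\leq\frac{p^3+p^2}{(p^2+1)(p^3+1)},\qquad c_{i,i+1}\leq\frac{p}{p^2+1}\quad(1\leq i\leq d-2),\qquad c_{d-1,d}^2\leq\frac{p}{p^2+1}.
\]
In particular, \(\sum_{j\neq i}c_{ij}\leq 15/16\) for every \(i\).
\end{lemma}
\begin{proof}
A residue of type \(\{i,j\}\) has compact stabilizer in \(\SU(V)\), and hence trivial stabilizer in \(\Delta\). So \(\bH\), \(\bH_i\) and \(\bH_j\) are compatible orthogonal sums over the orbits of such residues, and we can work with a single residue \(R\).

If \(|i-j|\geq 2\), then \(R\) is the product of an \(i\)-panel and a \(j\)-panel. The two projections act on different factors, so they commute, and \(c_{ij}=0\).

If \(j=i+1\) and \(i\geq1\), the point \(s\) is constant on \(R\), and our space is \(\Hh_s\otimes\ell^2(R)\). So \(c_{ij}\) is at most the normalized second singular value of the incidence graph of \(R\). For a projective plane of order \(a\) this is \(\sqrt a/(a+1)\), and for a generalized quadrangle of order \((a,b)\) its square is \((a+b)/((a+1)(b+1))\), cf.~\cite{FH}. If \(j<d\), then \(R\) is the projective plane over \(\IF_{p^2}\). If \(j=d\), it is the quadrangle of a hermitian space of dimension four or five, which has order \((p^2,p)\) or \((p^2,p^3)\). This gives the second and third bounds.

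Finally, let \(\{i,j\}=\{0,1\}\). Then \(R\) is the set of incident pairs of a special point and a curve on a two-dimensional stratum \(Y\). Only the restriction of \(\Hh\) to the profinite group \(\efg(Y)\) matters. By the Peter--Weyl theorem, this is a Hilbert sum of irreducible representations with finite image. Each of them is a summand of the permutation representation of a connected Galois cover \(Y'\to Y\), so it is enough to treat this permutation representation.

Our space is now the space of functions on the incident pairs \((s,C)\) in \(Y'\). The subspace \(\bH_0\) consists of the functions of \(C\), and \(\bH_1\) of the functions of \(s\). For \(f\in\bH_0\), we have
\[
\|f\|^2=(p^3+1)\sum_Cm_C|f(C)|^2,\qquad\|P_1f\|^2=\frac1{p^2+1}\sum_s\Big|\sum_{C\ni s}f(C)\Big|^2.
\]
If \(f\) is orthogonal to \(\bH_0\cap\bH_1\), it is orthogonal to the constants, so \(\sum m_Cf(C)=0\). The first bound now follows from Proposition \ref{prop hodge}.

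For \(p\geq3\), the three bounds give \(c_{01}<0.36\), \(c_{i,i+1}\leq0.3\) and \(c_{d-1,d}<0.55\). So each sum in the last claim is less than \(0.91\).
\end{proof}

The passage from these local bounds to a global one is standard, cf.~\cite{DJ,Kas}, and we include the argument.

\begin{proposition}\label{prop gap}
Let \(P\) be the orthogonal projection onto \(\bigcap_i\bH_i\). For every \(f\in\bH\),
\[
\|f-Pf\|^2\leq16\sum_{i=0}^d\|f-P_if\|^2.
\]
\end{proposition}
\begin{proof}
Put \(Q_i=1-P_i\). On the orthogonal complement of \(\bH_i\cap\bH_j\), the operator \(P_i+P_j\) has norm at most \(1+c_{ij}\). Indeed, it equals \(AA^*\) for the addition map \(A\) from the direct sum of the two subspaces. So \((Q_i+Q_j)^2\geq(1-c_{ij})(Q_i+Q_j)\), or equivalently
\[
Q_iQ_j+Q_jQ_i\geq-c_{ij}(Q_i+Q_j).
\]
Summing over all pairs and using Lemma \ref{lem angles}, we find that \(Q=\sum Q_i\) satisfies \(Q^2\geq Q/16\). Hence \(Q\geq1/16\) on the orthogonal complement of its kernel, and this kernel is \(\bigcap_i\bH_i\).
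\end{proof}

For each of the finitely many superspecial points \(s\) of \(Z\), choose a path from \(z\) to \(s\). This identifies \(\Hh_s\) with \(\Hh\), and turns each path between superspecial points into an element of \(\Pi\). Let \(\Sigma\subset\Pi\) be the set of elements coming from paths inside a single Fermat curve. It is compact, being a finite union of continuous images of torsors under profinite groups.

\begin{theorem}\label{thm T}
The pair \((\Sigma,1/4)\) is a Kazhdan pair for \(\Pi\). In particular, \(\Pi\) has property (T).
\end{theorem}
\begin{proof}
Let \(v\in\Hh\) be a unit vector with \(\varepsilon=\sup_{g\in\Sigma}\|gv-v\|<1/4\), and let \(f\in\bH\) be the constant function with value \(v\). Then \(f\in\bH_i\) for \(i\geq 1\).

Consider a \(0\)-panel with curve \(C\), and a superspecial point \(s\in C\). Averaging \(v\) over \(\efg(C,s)\) gives a flat section over \(C\). Its value at a superspecial point \(s'\) is the average of \(gv\) over the paths \(g\) from \(s\) to \(s'\) in \(C\), so it is within \(\varepsilon\) of \(v\). Hence \(\|f-P_0f\|\leq\varepsilon\|f\|\). By Proposition \ref{prop gap} we get \(\|f-Pf\|<\|f\|\), so that \(Pf\neq0\). We conclude by \eqref{eq invariants}.
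\end{proof}

\begin{corollary}\label{cor expander}
For every connected finite étale cover \(T\to Z\), the random walk of Theorem \ref{intro expander} on the superspecial points of \(T\) has spectral gap at least \(1/16\).
\end{corollary}
\begin{proof}
Let \(\Hh\) be the permutation representation of \(T\). A function \(f\) of mean zero on the superspecial points of \(T\) defines an element of \(\bigcap_{i\geq1}\bH_i\) with \(Pf=0\). The group \(\SU(V)\) is transitive on chambers, so the number of chambers containing a point, or an incident point and curve, is constant. It follows that \(\langle P_0f,f\rangle/\|f\|^2\) is the Rayleigh quotient of the walk. By Proposition \ref{prop gap}, it is at most \(15/16\).
\end{proof}

\section{Unitary Shimura varieties}\label{sec Shimura}

We keep \(n\geq 4\). An arithmetic lattice in \(\SU(n,1)\) comes from a CM extension \(E/F\) and a central simple \(E\)-algebra of degree \(n+1\) with an involution of the second kind, which has signature \((n,1)\) at one real place of \(F\) and is definite at the others. The simplest type is the case of a matrix algebra. Let \(G^1\) be the special unitary group, and \(G/\IQ\) the group of unitary similitudes with rational multiplier. We assume that \(G^1\) is anisotropic.

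The group \(G\) defines a Shimura variety of PEL type. Fix a neat level \(K\), and a connected component \(\Gamma\backslash\mathbb{B}^n\). By neatness, \(\Gamma\) is a torsion-free congruence subgroup of \(G^1(F)\).

\begin{definition}\label{def admissible}
An odd prime \(p\) is \emph{admissible} if it splits completely in \(F\), all primes of \(F\) above it are inert in \(E\), the PEL datum is unramified at \(p\), and \(K=K_pK^p\) with \(K_p\) hyperspecial and \(K^p\) neat.
\end{definition}

The first two conditions say that the Frobenius at \(p\) is complex conjugation in the Galois closure of \(E\). So the admissible primes have positive density.

Fix an admissible prime \(p\). The component has a smooth projective model \(X\) over the Witt vectors of \(k\) \cite{Kot,Lan}. The specialization map \(\widehat\Gamma\to\efg(X_k)\) is surjective, and induces an isomorphism on maximal prime-to-\(p\) quotients \cite[Exp.~X]{SGA1}. The level structures away from \(p\) define a homomorphism
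\[
\eta\colon\efg(X_k)\to K^p,
\]
whose restriction to \(\Gamma\) is, up to conjugation, the natural inclusion.

By Morita equivalence, the \(p\)-divisible group at a point of \(X_k\) amounts to one unitary \(p\)-divisible group for each prime of \(F\) above \(p\). For one such prime \(\mathfrak p\) it has signature \((n,1)\). The others have definite signature and are rigid. So the perfection of each connected component of the basic Rapoport--Zink space is isomorphic to \(\Mm_n\). Let \(Z\subset X_k\) be the supersingular locus.

\begin{proposition}\label{prop lefschetz}
The scheme \(Z\) is connected, and \(\efg(Z,z)\to\efg(X_k,z)\) is an isomorphism.
\end{proposition}
\begin{proof}
There is one Ekedahl--Oort stratum \(S_i\) of each dimension \(0\leq i\leq n\), and \(Z\) is a closed union of such strata, of pure dimension \(d\) \cite{VW}. So \(Z=\overline{S_d}\). By \cite{Box,GK}, each \(S_i\) is the non-vanishing locus in \(\overline{S_i}\) of a section \(h_i\) of a positive power of the ample Hodge line bundle.

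We construct, by descending induction, local complete intersections \(Z_i\subseteq X_k\) with support \(\overline{S_i}\), starting from \(Z_n=X_k\). Given \(Z_i\), some \(p\)-power of \(h_i\) lifts from \(\overline{S_i}\) to its nilpotent thickening \(Z_i\). The lift is a nonzero divisor, since \(Z_i\) is Cohen--Macaulay and \(S_i\) is dense. Let \(Z_{i-1}\) be its zero scheme. Its support is a union of strata of pure dimension \(i-1\), and so equals \(\overline{S_{i-1}}\).

By Grothendieck's Lefschetz theorem \cite[Exp.~XII, Corollaire 3.5]{SGA2}, an ample Cartier divisor in a projective local complete intersection of pure dimension at least three has the same \(\pi_0\) and the same \(\efg\). As \(d\geq 2\), this applies to \(Z_{i-1}\subset Z_i\) for all \(i>d\).
\end{proof}

By the uniformization theorem \cite[Theorem 6.30]{RZ} and the connectedness of \(Z\), the perfection of \(Z\) is \(\Delta\backslash\Mm_n\). Here \(\Delta\) is the group of quasi-isogenies which respect the level structure and stabilize a component of the Rapoport--Zink space. The multiplier of such a quasi-isogeny is \(1\), and its reduced norm is a root of unity, hence \(1\) by neatness. So \(\Delta\) is a torsion-free \(\{\mathfrak p\}\)-arithmetic congruence subgroup of a totally definite inner form \(I^1\) of \(G^1\). In particular, it is a cocompact lattice in \(I^1(F_{\mathfrak p})=\SU(V)\).

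The kernel of \(\Pi\to\Delta\) is \(\pefg(\Mm_n)\). Thus parts (1) and (2) of Theorem \ref{main} follow from Theorem \ref{thm T}, Proposition \ref{prop generation} and Corollary \ref{cor large}. Part (3) follows from Proposition \ref{prop lefschetz} and (b), and Theorem \ref{intro expander} follows from Proposition \ref{prop lefschetz} and Corollary \ref{cor expander}. It remains to prove part (4).

\begin{theorem}\label{thm congruence}
Let \(\rho\colon\Gamma\to Q\) be a surjection onto a finite group of order prime to \(p\), and let \(T\to X_k\) be the corresponding Galois cover. If \(\ker\rho\) is a congruence subgroup, then \(T\) splits over every Fermat curve. If \(\Gamma\) is of the simplest type, the converse holds.
\end{theorem}
\begin{proof}
We view \(\rho\) as a homomorphism on \(\efg(X_k)=\widehat\Pi\). The uniformization is compatible with level structures. So the restriction of \(\eta\) to \(\Pi\) is the composition of \(\Pi\to\Delta\) with the natural inclusion \(\Delta\to K^p\). We also note that the hyperspecial group \(\SU_{n+1}(\IZ_p)\) is generated by its pro-\(p\) subgroups, so it has no nontrivial continuous homomorphism to \(Q\).

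By strong approximation, the congruence completion of \(\Gamma\) is the product of \(\operatorname{im}\eta\) and one copy of \(\SU_{n+1}(\IZ_p)\) for each prime of \(F\) above \(p\). Hence \(\ker\rho\) is a congruence subgroup if and only if \(\rho\) factors through \(\eta\). In that case \(\rho|_\Pi\) factors through \(\Delta\), so \(T\) splits over all of \(\Mm_n\).

Conversely, suppose \(T\) splits over every Fermat curve. By Proposition \ref{prop generation}, \(\rho|_\Pi\) factors through \(\Delta\). If \(\Gamma\) is of the simplest type, \(I^1\) is the special unitary group of a hermitian form in \(n+1\geq5\) variables over \(E\), and has rank \(d\geq2\) at \(\mathfrak p\). For such groups, the Margulis--Platonov conjecture is known and the \(\{\mathfrak p\}\)-congruence kernel is central; see \cite[Chapter 9]{PlR} and \cite{PR10}. This kernel is therefore dual to the metaplectic kernel, which is trivial because \(\mathfrak p\) is a finite place at which \(I^1\) is isotropic \cite{PR96}.

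So \(\widehat\Delta\) is the congruence completion of \(\Delta\). By strong approximation, this is the product of the closure of \(\Delta\) in \(K^p\) and one copy of \(\SU_{n+1}(\IZ_p)\) for each prime above \(p\) other than \(\mathfrak p\). The homomorphism \(\rho\) is trivial on the latter factors. Since \(\Pi\) has dense image in \(\efg(X_k)\), we conclude that \(\rho\) factors through \(\eta\).
\end{proof}

The type of \(\Gamma\) was only used for the congruence subgroup property of the higher rank lattice \(\Delta\). So the converse holds for any \(\Gamma\) for which \(\Delta\) has this property.

We finish with a consequence that only involves discrete groups. Call a subgroup of \(\Gamma\) \emph{\(m\)-almost congruence} if it has index at most \(m\) in a congruence subgroup of level prime to \(p\).

\begin{corollary}
For every \(m<p\), there is a finitely generated discrete group with property (T) which surjects onto \(\Gamma/\Gamma'\) whenever the normal subgroup \(\Gamma'\) is a finite intersection of \(m\)-almost congruence subgroups.
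\end{corollary}
\begin{proof}
Let \(Y\) be a component of the normalization of \(Z\). Since \(\efg(Y)\) is topologically finitely generated \cite[Exp.~X]{SGA1}, there is a finite Galois cover \(Y^{(m)}\to Y\) which splits all covers of degree at most \(m\). By (d), the geometric covers of \(Z\) which split over every \(Y^{(m)}\) are classified by a finitely generated discrete quotient \(\Pi_m\) of \(\Pi\). This quotient has property (T) by Theorem \ref{thm T}.

A congruence subgroup of level prime to \(p\) defines a finite étale cover \(X'\to X\), which splits over each \(Y\). A subgroup of index at most \(m\) in it has a normal core of index dividing \(m!\), which is prime to \(p\). So it defines a finite étale cover of \(X'\). Over \(Y\), all components of this cover have degree at most \(m\), so it splits over \(Y^{(m)}\). The same then holds for fibre products of such covers. Hence the homomorphism \(\Pi\to\Gamma/\Gamma'\), which is surjective by Proposition \ref{prop lefschetz}, factors through \(\Pi_m\).
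\end{proof}

\end{document}
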